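\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=2.1cm,right=2.1cm,top=2.3cm,bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\ove}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\git}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator{\GL}{GL}
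\DeclareMathOperator{\Kss}{Kss}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\title{K-moduli wall crossings are global variations of GIT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, the K-moduli stacks of log Fano pairs $(X,\sum c_iD_i)$ with $D_i\sim_\bQ-K_X$ are the semistable quotient stacks of one reductive group action on one projective scheme, for ample linearizations depending affinely on the coefficients. The main step is to show that sections of the CM line bundles extend across all walls and form a finitely generated ring, whose nullcones are the K-unstable loci. When the general pair $(X,D)$ is a klt Calabi--Yau pair, the variation continues, after normalization, to the Baily--Borel and KSBA compactifications.
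\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

K-stability was modelled on Geometric Invariant Theory (GIT), but the K-moduli spaces of log Fano pairs were constructed by other means (cf.\ Theorem \ref{thm:Kmoduli} and \cite{Xu25}). There are good reasons for this. The CM line bundle need not be ample on the Hilbert scheme \cite{FR06}, and a K\"ahler--Einstein Fano manifold can be asymptotically Chow unstable \cite{OSY12}. In the same way, KSBA moduli spaces do not in general arise from asymptotic GIT \cite{WX14}.

On the other hand, the K-moduli spaces of pairs $(X,cD)$ change with $c$ just as GIT quotients change with the linearization \cite{DH98,Tha96}. Ascher, DeVleming and Liu \cite{ADL24} proved that there are finitely many walls, and that each wall crossing is a variation of GIT quotients (VGIT) locally on the moduli space at the wall. Zhou \cite{Zho23,Zho26} extended the wall-chamber structure to non-smoothable pairs and to several boundary divisors. Global comparisons have been made case by case, for instance in \cite{GMGS21,Pap22,ADL23}; see \cite{DeV26} for a survey. Martinez-Garcia, Papazachariou and Zhao \cite{MGPZ} treat a situation in which both $X$ and $D$ have moduli. They identify all the K-moduli stacks of log del Pezzo pairs of degrees $3$ and $4$ with VGIT quotients. In degree $2$ they obtain a global quotient for $c>\frac14$, and at the end of \cite[\S4]{MGPZ} they raise the question of a description valid for all $c$.

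These comparisons start from a classification of the varieties that can occur, and then apply the Paul--Tian criterion \cite{PT06}, \cite[Theorem 3.4]{OSS16} on a projective parameter space where the CM line bundle happens to be ample. Neither ingredient is available in general. In this paper we show that a global VGIT description nevertheless always exists.

Fix positive integers $n,k,I_1,\dots,I_k$ and a positive rational number $V$. A \emph{Fano couple} is a tuple $(X,D_1,\dots,D_k)$, where $X$ is a $\bQ$-Fano variety of dimension $n$ and volume $V$, and $I_iD_i\in|-I_iK_X|$. No condition is imposed on the singularities of the $D_i$. Write $|c|=\sum c_i$ and $cD=\sum c_iD_i$, and let
\[
\Delta=\{c\in\bR^k : c_i>0,\ |c|<1\}.
\]
For rational $c\in\Delta$, let $\cM^K(c)$ be the reduced stack of couples for which $(X,cD)$ is K-semistable, and let $\ove M^K(c)$ be its good moduli space. Only finitely many different stacks occur. Hence a large enough compact rational polytope $P\subset\Delta$ contains points of every chamber and every wall.

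\begin{theorem}[cf.\ Section \ref{sec:iso}]\label{thm:main}
Let $P\subset\Delta$ be a compact rational polytope. There are a reduced projective scheme $W$, a reductive group $G=\GL_N\times\bG_m^{k+1}$ acting on $W$, and ample $G$-linearized $\bQ$-line bundles $\cL_c$ depending affinely on $c$, such that
\[
\cM^K(c)\simeq[W^{ss}(\cL_c)/G]\qquad\text{and}\qquad \ove M^K(c)\simeq W\git_{\cL_c}G
\]
for every rational $c\in P$. These isomorphisms commute with the wall-crossing morphisms, and identify $\cL_c$ with a positive multiple of the CM line bundle.
\end{theorem}

By taking closures in $W$, we obtain the same statement for any closed locus of couples, such as the smoothable ones.

Theorem \ref{thm:main} rests on an analogue of Hilbert's finiteness theorem and of his description of the nullcone. Up to a positive factor, the CM line bundle of $(X,cD)$ is a $\bQ$-line bundle $\Lambda_c$ that is affine in $c$. Let $\cU_P$ be the union of the stacks $\cM^K(c)$ for rational $c\in P$. The sections over $\cU_P$ of the multiples of the $\Lambda_c$, $c\in P$, form a multigraded ring $R(\cU_P,P)$, defined in \eqref{eq:ring}.

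\begin{theorem}[cf.\ Propositions \ref{prop:extend}, \ref{prop:vanish}, \ref{prop:fg}]\label{thm:ring}
The ring $R(\cU_P,P)$ is finitely generated. For every rational $c\in P$, the following hold.
\begin{enumerate}
\item A point of $\cU_P$ lies in $\cM^K(c)$ if and only if some section over $\cU_P$ of a positive multiple of $\Lambda_c$ does not vanish at it.
\item Let $s$ be a section over $\cM^K(c)$ of a positive multiple of $\Lambda_c$. For any family of Fano couples over a reduced scheme $S$ of finite type, a power of $s$ extends from the K-semistable locus to a section on all of $S$ that vanishes on the K-unstable locus.
\end{enumerate}
\end{theorem}

Thus one finite list of invariants detects K-semistability in all families of Fano couples, although the couples are not bounded.

The K-moduli spaces stop at the Calabi--Yau coefficient, but the variation of GIT does not. Take $k=1$, and let $\cC$ be an irreducible closed locus of couples whose general member $(X,D)$ is klt. Then $(X,(1+\epsilon)D)$ is a stable pair, which gives a KSBA compactification. The Hodge line bundle on its normalization is semiample by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}, and its ample model is the Baily--Borel compactification.

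\begin{theorem}[cf.\ Section \ref{sec:CY}]\label{thm:CY}
Let $a\in(0,1)$ be a rational number such that $(X,aD)$ is K-semistable for general $(X,D)\in\cC$, and let $0<\epsilon\ll1$ be rational. There are a projective variety $W$, a reductive group $G$ acting on it, and ample linearizations $\cL_c$ depending affinely on $c\in[a,1+\epsilon]\cap\bQ$, with the following properties.
\begin{enumerate}
\item If $c<1$, then $[W^{ss}(\cL_c)/G]$ is the normalization of $\cC\cap\cM^K(c)$.
\item If $c=1$, then $W\git_{\cL_c}G$ is the Baily--Borel compactification.
\item If $c>1$, then $[W^{ss}(\cL_c)/G]$ is the normalization of the KSBA compactification.
\end{enumerate}
\end{theorem}

A wall crossing of this shape was conjectured for plane curves in \cite{ADL24}. It was constructed in \cite{ABB23}, and for surfaces in \cite{BL24}, using a moduli stack at the wall that is in general not of finite type. Theorem \ref{thm:CY} makes it part of a single ordinary GIT problem, in every dimension. In Section \ref{sec:app} we apply these results to log del Pezzo pairs of all degrees and to plane curves, and we prove that CM volumes of K-moduli spaces are log-concave in $c$.

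The generality has a cost. Unlike the parameter spaces of \cite{MGPZ}, the scheme $W$ is not explicit, so our results do not locate the walls or classify the semistable pairs. The K-moduli theorem is an input to the proof, and we do not reprove it. We also do not treat boundaries that are not proportional to $-K_X$.

Several ideas come from earlier work. The comparison with GIT at a single wall follows the local picture of \cite{ADL24}. Extending sections over the unstable locus is in the spirit of Teleman's quantization theorem \cite{Tel00}, and its counterpart over curves is the minimization of the CM degree \cite{WX14,Hat24}. Recovering birational models as torus quotients of a multigraded ring is the method of Thaddeus \cite{Tha96} and Hu--Keel \cite{HK00}.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the results that we use. In Section \ref{sec:sections} we extend sections of CM line bundles across walls and determine their common zeros. In Section \ref{sec:iso} we prove finite generation and construct $W$, proving Theorems \ref{thm:main} and \ref{thm:ring}. Section \ref{sec:CY} proves Theorem \ref{thm:CY}, and Section \ref{sec:app} contains the applications.

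\section{Preliminaries}\label{sec:prelim}

\begin{convention}
We work over $\bC$ and follow \cite{KM98} for singularities of pairs. All moduli stacks carry their reduced structure, so a section of a line bundle is determined by its values at $\bC$-points. Multiples of $\bQ$-line bundles are taken sufficiently divisible.
\end{convention}

\subsection{K-stability of log Fano pairs}

Let $x=(X,D_1,\dots,D_k)$ be a Fano couple. For a prime divisor $E$ over $X$, let $A_X(E)$ be its log discrepancy and let $S_X(E)=\frac1V\int_0^\infty\vol(-K_X-tE)\,dt$. For $c\in\bR^k_{\geq0}$, set
\[
\theta_x(c)=\inf_E\frac{A_X(E)-\ord_E(cD)}{S_X(E)}-(1-|c|).
\]
Suppose that $c$ is rational and $|c|<1$. If $(X,cD)$ is klt, then $\theta_x(c)=(1-|c|)(\delta(X,cD)-1)$, where $\delta$ is the stability threshold. Otherwise $\theta_x(c)\leq-(1-|c|)$. By the valuative criterion \cite{Fuj19,Li17}, the pair $(X,cD)$ is K-semistable if and only if $\theta_x(c)\geq0$.

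\begin{lemma}\label{lem:theta}
We have $|\theta_x(c)-\theta_x(c')|\leq n\sum|c_i-c_i'|$. If $(X,D_k)$ is klt, then $\theta_x(0,\dots,0,1)>0$.
\end{lemma}

\begin{proof}
By \cite{BJ20}, we have $0\leq\ord_E(D_i)\leq(n+1)S_X(E)$. So $\theta_x$ is an infimum of affine functions whose partial derivatives lie in $[-n,1]$. If $(X,D_k)$ is klt, then $(X,(1+\epsilon)D_k)$ is lc for some $\epsilon>0$. Hence $\theta_x(0,\dots,0,1)\geq\frac{\epsilon}{1+\epsilon}\delta(X)>0$.
\end{proof}

\begin{theorem}\label{thm:known}
Let $c\in\Delta$ be rational, and let $(X,D_1,\dots,D_k)$ be a Fano couple with $(X,cD)$ klt.
\begin{enumerate}
\item \textup{(\cite{LX14}, \cite[Lemma 3.1]{LWX21})} If $(X,cD)$ is K-semistable, then a normal test configuration with zero Futaki invariant is special and has K-semistable central fiber.
\item \textup{(\cite[Theorem 1.2]{LXZ22}, \cite{BLZ22})} If $\delta(X,cD)<1$, then there is a special test configuration with negative Futaki invariant whose central fiber has the same stability threshold as $(X,cD)$.
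\item \textup{(\cite{Jia20}, \cite[Theorem 1.1]{BLX22})} As the couple varies, $\delta(X,cD)$ takes only finitely many values in $[\frac12,1]$.
\end{enumerate}
\end{theorem}

For (3), note that $\delta(X,cD)\geq\frac12$ implies $\delta(X)\geq\frac12(1-|c|)$. These couples are therefore bounded by \cite{Jia20}, and $\min\{\delta,1\}$ is constructible by \cite{BLX22}.

Let $\Kss(x)$ be the closure of the set of $c\in\bQ^k_{\geq0}$ with $|c|<1$ for which $(X,cD)$ is K-semistable. Since $\theta_x$ is continuous, $(X,cD)$ is K-semistable for every rational $c\in\Kss(x)$ with $|c|<1$.

\begin{theorem}[{\cite{Zho26}, cf.\ \cite{ADL24,Zho23}}]\label{thm:polytopes}
Every nonempty $\Kss(x)$ is a rational polytope. For fixed $n,k,I_1,\dots,I_k,V$, only finitely many such polytopes occur.
\end{theorem}

\subsection{K-moduli spaces and CM line bundles}

A \emph{family of Fano couples} over $S$ consists of a flat projective morphism $f\colon\cX\to S$ and line subbundles $N_i\subset f_*\omega_{\cX/S}^{[-I_i]}$. We require that the fibers be $\bQ$-Fano of dimension $n$ and volume $V$, and that every $\omega^{[j]}_{\cX/S}$ be flat and commute with base change. The direct images are vector bundles by Kawamata--Viehweg vanishing. These families form an algebraic stack, locally of finite type, whose reduction we denote by $\cF$. It is a fiber product of projective bundles over the stack of $\bQ$-Fano varieties.

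The subbundle $N_i$ defines a divisor $I_i\cD_i$ on $\cX$, and $\cD_i\sim_\bQ-K_{\cX/S}+f^*\eta_i$ with $\eta_i=-\frac1{I_i}N_i$. Write $\langle\,\cdot\,\rangle^{n+1}$ for the Deligne self-pairing. On each open substack of $\cF$ of finite type we have the $\bQ$-line bundles
\[
\lambda_0=-\langle-K_{\cX/S}\rangle^{n+1},\qquad \lambda_i=(n+1)V\eta_i,\qquad \Lambda_c=(1-|c|)\lambda_0+\sum_{i=1}^kc_i\lambda_i .
\]
By multilinearity, the CM line bundle of $(\cX,c\cD)$ is
\begin{equation}\label{eq:CM}
-\langle-K_{\cX/S}-c\cD\rangle^{n+1}=(1-|c|)^n\Lambda_c .
\end{equation}
For cubic surfaces with a hyperplane section, $\lambda_0=\cO(8,0)$ and $\eta_1=\cO(1,1)$. This gives the formula $\Lambda_c=\cO(8+c,9c)$ of \cite{GMGS21}.

\begin{theorem}[{K-moduli theorem, cf.\ \cite{LXZ22,XZ20,Xu25,Zho26}}]\label{thm:Kmoduli}
For rational $c\in\Delta$, the substack $\cM^K(c)\subset\cF$ is open and of finite type. It has a projective good moduli space $\ove M^K(c)$, and $\Lambda_c$ descends to an ample $\bQ$-line bundle on $\ove M^K(c)$.
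\end{theorem}

A morphism $\sigma\colon[\bA^1/\bG_m]\to\cF$ with $\sigma(1)=x$ gives a normal test configuration of $(X,cD)$ for every $c$. Its Futaki invariant is a positive multiple of the Hilbert--Mumford weight $\mu^{\Lambda_c}(\sigma)$, by \cite{PT06} and \cite[Theorem 2.6]{GMGS21}. We use Mumford's sign convention, so if $\mu^L(\sigma)<0$, then every section of a positive power of $L$ vanishes at $\sigma(1)$. Note that $\mu^{\Lambda_c}(\sigma)$ is affine in $c$.

Conversely, a special test configuration $(\cX,c\cD)$ of $(X,cD)$ defines such a morphism. Indeed, $\cX_0$ is a principal prime divisor, so $I_i\cD_i\sim-I_iK_\cX$. Hence $K_\cX$ is proportional to $K_\cX+c\cD$ and is $\bQ$-Cartier. The sheaves $\omega_\cX^{[j]}$ are then Cohen--Macaulay \cite[Corollary 5.25]{KM98}, so they commute with base change.

\begin{lemma}\label{lem:quotient}
Every open substack $\cU\subset\cF$ of finite type has the form $[Z/\GL_N]$, where $Z$ is an algebraic space of finite type. For any stack of this form, the preimage in $Z$ of an open substack with affine good moduli space is an affine scheme.
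\end{lemma}

\begin{proof}
Choose $m$ such that $-mK_X$ is very ample and has no higher cohomology for all points of $\cU$. Automorphisms act faithfully on $H^0(X,-mK_X)$, so the frame bundle $Z$ of $f_*\cO(-mK_{\cX/\cU})$ is an algebraic space. The preimage in the second assertion is affine over a cohomologically affine stack. It is therefore affine by Serre's criterion \cite[\S3]{Alp13}.
\end{proof}

\subsection{Variations of GIT quotients}

We need the following form of the Hilbert--Mumford criterion.

\begin{lemma}[{cf.\ \cite{MFK94}, \cite[Theorem 1.4]{Kem78}}]\label{lem:GIT}
Let a reductive group $H$ act on an affine scheme $Z$ of finite type, and let $L$ be an $H$-linearized line bundle. Let $Z^{ss}$ be the locus where some invariant section of a positive power of $L$ is nonzero.
\begin{enumerate}
\item The scheme $Q=\Proj\bigoplus_{m\geq0}H^0(Z,L^m)^H$ is projective over $Z\git H$ and is a good quotient of $Z^{ss}$. Every invariant section of a positive power of $L$ over $Z^{ss}$ has a power that extends to an invariant section over $Z$.
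\item A point $z$ lies in $Z^{ss}$ if and only if $\mu^L(z,\sigma)\geq0$ for every one-parameter subgroup $\sigma$ such that $\lim_{t\to0}\sigma(t)z$ exists in $Z$.
\item If $z\in Z^{ss}$, then the closed orbit in its fiber over $Q$ contains $\lim_{t\to0}\sigma(t)z$ for some $\sigma$ with $\mu^L(z,\sigma)=0$.
\end{enumerate}
\end{lemma}

\section{Sections of CM line bundles across walls}\label{sec:sections}

\begin{defn}
Let $s$ be a section of a line bundle over an open substack $\cM\subset\cF$, and let $\cW\subset\cF$ be open. We say that $s$ \emph{extends by zero} to $\cW$ if there is a section over $\cW$ that agrees with $s$ on $\cW\cap\cM$ and vanishes at every point of $\cW\setminus\cM$.
\end{defn}

Since our stacks are reduced, such an extension is unique. Its existence can therefore be checked on a smooth cover of $\cW$.

Let $c(t)$, $0\leq t\leq1$, be an affinely parametrized segment with rational endpoints such that $|c(0)|<1$ and $c(t)\in\Delta$ for $t>0$. Some coordinates of $c(0)$ may be zero. For rational $t$, let $\cM_t\subset\cF$ be the open substack where $(X,c(t)D)$ is K-semistable.

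\begin{lemma}\label{lem:onewall}
Let $0<u<v\leq1$ be rational numbers with $\cM_u\subset\cM_v$. Every section over $\cM_u$ of a positive multiple of $\Lambda_{c(0)}$ has a power that extends by zero to $\cM_v$.
\end{lemma}

\begin{proof}
Write $\ove M_u$ and $\ove M_v$ for the good moduli spaces. The inclusion induces a proper morphism $\ove M_u\to\ove M_v$. Cover $\ove M_v$ by finitely many affine open sets on which a multiple of $\Lambda_{c(v)}$ is trivial. It suffices to work over one of them, say $B$. By Lemma \ref{lem:quotient}, its preimage in $\cM_v$ is $[Z/H]$, with $Z$ affine and $H=\GL_N$. Let $Z_u\subset Z$ be the preimage of $\cM_u$, and let $L$ be a positive multiple of $\Lambda_{c(0)}$. We have
\[
(v-u)\Lambda_{c(0)}=v\Lambda_{c(u)}-u\Lambda_{c(v)},
\]
so on $[Z/H]$ the bundle $L$ is a positive multiple of $\Lambda_{c(u)}$. Let $Z^{ss}\to Q$ be as in Lemma \ref{lem:GIT}. We claim that $Z_u$ is open and closed in $Z^{ss}$.

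Let $z\in Z_u$. A one-parameter subgroup under which $z$ has a limit defines a test configuration. Its Futaki invariant at $c(u)$ is nonnegative, so $z\in Z^{ss}$ by Lemma \ref{lem:GIT}(2). By Lemma \ref{lem:GIT}(3) and Theorem \ref{thm:known}(1), the closed orbit in the fiber of $z$ over $Q$ also lies in $Z_u$. Every orbit in this fiber has the closed orbit in its closure, and $Z_u$ is open and invariant. Hence $Z_u$ contains the whole fiber.

It follows that $Z_u$ is the preimage of an open subset $Q_u\subset Q$, and that $Q_u$ is a good moduli space of $[Z_u/H]$. By uniqueness of good moduli spaces \cite{Alp13}, $Q_u$ is isomorphic over $B$ to the preimage of $B$ in $\ove M_u$. Thus $Q_u$ is proper over $B$, and so it is closed in $Q$. This proves the claim.

The given section now extends by zero to $Z^{ss}$. By Lemma \ref{lem:GIT}(1), a power of it extends to an invariant section on $Z$. This section vanishes outside $Z^{ss}$, by the definition of $Z^{ss}$.
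\end{proof}

To reach couples that are K-unstable for all coefficients, we add one more boundary divisor.

\begin{prop}\label{prop:extend}
Let $c\in\Delta$ be rational, and let $s$ be a section over $\cM^K(c)$ of a positive multiple of $\Lambda_c$. For every open substack $\cW\subset\cF$ of finite type, a power of $s$ extends by zero to $\cW$.
\end{prop}

\begin{proof}
Choose $I_{k+1}\geq2$ such that $-I_{k+1}K_X$ is very ample for all points of $\cW$. Let $\cF^+$ be the stack of couples with $k+1$ divisors, and let $\Delta^+$ be the corresponding simplex. The forgetful morphism $\cF^+\to\cF$ is smooth, and $\Lambda_c$ pulls back to $\Lambda_{(c,0)}$.

For a point of $\cW$, a general choice of $D_{k+1}$ makes $(X,D_{k+1})$ klt. By Lemma \ref{lem:theta}, the enlarged couple is K-semistable at every rational $c^+\in\Delta^+$ close to $(0,\dots,0,1)$. The open images in $\cF$ of finitely many stacks $\cM^K(c^+)$ therefore cover $\cW$. So it suffices to extend a power of the pullback of $s$ by zero to one such stack.

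Consider the segment $c(t)=(1-t)(c,0)+tc^+$ and the substacks $\cM_t\subset\cF^+$. The pullback of $s$ is a section over $\cM_0$. By Theorem \ref{thm:polytopes}, there are rational numbers $0=t_0<\dots<t_l=1$ such that $\cM_t$ is constant on each interval $(t_{j-1},t_j)$. Choose a rational number $u_j$ in this interval. The polytopes are closed and convex, so
\[
\cM_{u_j}\subset\cM_{t_{j-1}}\cap\cM_{t_j}\qquad\text{and}\qquad\cM_0\cap\cM_{t_j}\subset\cM_{u_j}.
\]
Suppose that a power of $s$ extends by zero to $\cM_{t_{j-1}}$, which is trivially true for $j=1$. Restrict this extension to $\cM_{u_j}$, and use Lemma \ref{lem:onewall} to extend a further power by zero to $\cM_{t_j}$. By the second inclusion, the result agrees with a power of $s$ on $\cM_0\cap\cM_{t_j}$, and it vanishes elsewhere. Induction on $j$ gives the assertion for $\cM_1=\cM^K(c^+)$.
\end{proof}

\begin{prop}\label{prop:vanish}
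Let $P\subset\Delta$ be a compact rational polytope, and let $c\in P$ be rational. Every section over $\cU_P$ of a positive multiple of $\Lambda_c$ vanishes outside $\cM^K(c)$.
\end{prop}

\begin{proof}
Let $x\in\cM^K(c')\setminus\cM^K(c)$ with $c'\in P$. We look for a destabilizing degeneration of $x$ that stays in $\cU_P$. Set $c(t)=(1-t)c+tc'$, and let $v$ be the least $t\in[0,1]$ with $c(t)\in\Kss(x)$. Then $v$ is positive and rational, and $\theta_x(c(v))=0$.

For rational $t<v$ close to $v$, the pair $(X,c(t)D)$ is klt and K-unstable. Theorem \ref{thm:known}(2) gives a morphism $\sigma_t\colon[\bA^1/\bG_m]\to\cF$ that degenerates $x$ to a couple $x_t$, with
\[
\mu^{\Lambda_{c(t)}}(\sigma_t)<0\qquad\text{and}\qquad\theta_{x_t}(c(t))=\theta_x(c(t)).
\]
The Lipschitz constant in Lemma \ref{lem:theta} does not depend on the couple. Hence $\theta_{x_t}(c(v))\to0$ as $t\to v$. By Theorem \ref{thm:known}(3), the negative values of $\theta$ at $c(v)$ do not accumulate at zero. So for $t$ close to $v$ we have $x_t\in\cM^K(c(v))$, and $\sigma_t$ takes values in $\cU_P$.

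Fix such a $t$. The affine function $u\mapsto\mu^{\Lambda_{c(u)}}(\sigma_t)$ is negative at $u=t$. It is nonnegative at $u=v>t$, because $x\in\cM^K(c(v))$. It is therefore negative at $u=0$, and every section of a positive multiple of $\Lambda_c$ vanishes at $x$.
\end{proof}

\section{Isomorphisms of VGIT and K-moduli in all dimensions}\label{sec:iso}

We prove two general statements, which will be used again in Section \ref{sec:CY}. Let $\cU=[Z/H]$, where $H=\GL_N$ and $Z$ is a reduced quasi-separated algebraic space of finite type. Let $L_0,\dots,L_k$ be line bundles on $\cU$, and write $L^m=\bigotimes L_i^{m_i}$ for $m\in\bZ^{k+1}$. For $c\in\bR^k$, put $\wh c=(1-|c|,c_1,\dots,c_k)$. For $\tau\subset\bR^k$, put
\[
\Sigma(\tau)=\{m\in\bZ^{k+1}: m=\ell\,\wh c\text{ for some }c\in\tau\text{ and }\ell>0\}.
\]
Here $\ell=\sum m_i$ is a positive integer. For a compact rational polytope $P\subset\bR^k$, define
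\begin{equation}\label{eq:ring}
R=R(\cU,P)=\bigoplus_{m\in\Sigma(P)\cup\{0\}}R_m,\qquad R_m=H^0(\cU,L^m).
\end{equation}
For a homogeneous element $s\in R$, let $\cU_s$ be its nonvanishing locus. For rational $c\in P$, let $\cU^{ss}(c)$ be the union of the $\cU_s$ with $s\in R_{\ell\wh c}$ and $\ell>0$. In our applications $L_i=e\lambda_i$ for a fixed divisible integer $e$, so that $L^{\ell\wh c}=e\ell\Lambda_c$.

\subsection{Finite generation}

\begin{prop}\label{prop:fg}
Suppose that $P$ has a rational triangulation, and that $\cU$ is covered by open substacks $\cM_\tau$ with projective good moduli spaces, indexed by the relatively open simplices $\tau$. Assume that:
\begin{enumerate}
\item[(a)] the restriction $R_m\to H^0(\cM_\tau,L^m)$ is injective for $m\in\Sigma(\tau)$;
\item[(b)] $\cM_\tau\subset\cU^{ss}(p)$ for every vertex $p$ of $\tau$.
\end{enumerate}
Then $R_0$ is finite-dimensional and $R$ is a finitely generated $\bC$-algebra.
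\end{prop}

\begin{proof}
The space $R_0$ embeds in $\prod_\tau H^0(\cM_\tau,\cO)$, which is finite-dimensional.

Fix $\tau$, with vertices $p_0,\dots,p_l$ and good moduli space $\pi\colon\cM_\tau\to M$. By (b), there are weights $w_j\in\Sigma(\{p_j\})$ and finite-dimensional subspaces $E_j\subset R_{w_j}$ with no common zero on $\cM_\tau$. Each $E_j$ defines a morphism from $\cM_\tau$ to a projective space, and this morphism factors through $M$. Thus $L^{w_j}|_{\cM_\tau}=\pi^*A_j$ for a line bundle $A_j$ on $M$ generated by $E_j$.

The total space $Y$ of $\bigoplus_jA_j^{-1}$ is a closed subscheme of $M\times\Spec S_\tau$, where $S_\tau=\Sym(\bigoplus_jE_j)$. So $Y$ is proper over $\Spec S_\tau$. For $w\in\bZ^{k+1}$, the sheaf $\pi_*L^w$ is coherent \cite[Theorem 4.16]{Alp13}. The global sections of its pullback to $Y$ therefore form a finite $S_\tau$-module. By the projection formula, this module is
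\[
\bigoplus_{a_0,\dots,a_l\geq0}H^0\big(\cM_\tau,L^{w+\sum a_jw_j}\big).
\]
The $w_j$ are linearly independent. Every lattice point in the cone that they span is uniquely of the form $w+\sum a_jw_j$, with $a_j\in\bZ_{\geq0}$ and $w$ one of the finitely many lattice points of a fundamental parallelepiped. Hence
\[
\bigoplus_{m\in\Sigma(\ove\tau)\cup\{0\}}H^0(\cM_\tau,L^m)
\]
is a finite $S_\tau$-module. Since $\Sigma(\tau)+w_j\subset\Sigma(\tau)$, condition (a) shows that $R_\tau=\bigoplus_{m\in\Sigma(\tau)}R_m$ is a submodule of it. So $R_\tau$ is finite over $S_\tau$.

Finally, $R=R_0\oplus\bigoplus_\tau R_\tau$. It is generated by $R_0$, the spaces $E_j$ for all $\tau$, and module generators of the $R_\tau$.
\end{proof}

\subsection{Construction of the parameter space}

\begin{prop}\label{prop:master}
Suppose that $R$ is finitely generated and $R_0$ is finite-dimensional. Call a rational point $c\in P$ \emph{good} if $\cU_s$ has an affine good moduli space for all $s\in R_{\ell\wh c}$ and $\ell>0$. Assume that at most one rational point of $P$ is not good.

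Then there are a reduced projective scheme $W$ with an action of $G=H\times\bG_m^{k+1}$, ample linearizations $\cL_c$ depending affinely on $c$, and a morphism $\iota\colon\cU\to[W/G]$ with $\iota^*\cL_c=L^{\wh c}$, such that:
\begin{enumerate}
\item $W\git_{\cL_c}G=\Proj\bigoplus_\ell R_{\ell\wh c}$ for every rational $c\in P$;
\item $\iota$ restricts to an isomorphism $\cU^{ss}(c)\simeq[W^{ss}(\cL_c)/G]$ for every good $c$.
\end{enumerate}
If $\cU$ is irreducible, then so is $W$.
\end{prop}

\begin{proof}
Let $T=\bG_m^{k+1}$, and let $\wh Z=\Spec_Z\bigoplus_{m\in\bZ^{k+1}}L^m$, a $T$-torsor over $Z$. Then $\cU=[\wh Z/G]$. The $H$-invariant functions on $\wh Z$ of weight $m$ are the elements of $H^0(\cU,L^m)$. In particular, $R\subset\cO(\wh Z)$. We do not know that $\cO(\wh Z)$ is finitely generated, so we replace it by a subalgebra.

Choose homogeneous generators $r_1,\dots,r_q$ of $R$ over $R_0$, of nonzero weights. Call $r_j$ good if its weight lies on the ray of a good point. In that case the nonvanishing locus $\wh Z_{r_j}$ is affine of finite type, by Lemma \ref{lem:quotient}. Its coordinate ring is $\cO(\wh Z)_{r_j}$, because $\wh Z$ is quasi-compact and quasi-separated. Moreover, $\cO(\wh Z)$ is a union of finite-dimensional representations of $G$. We can therefore choose a finite-dimensional $G$-stable subspace $E\subset\cO(\wh Z)$ such that the algebra $B$ generated by $E$ satisfies
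\[
R\subset B\qquad\text{and}\qquad B_{r_j}=\cO(\wh Z)_{r_j}\quad\text{for all good }r_j .
\]
The equivariant morphism $\wh Z\to\Spec B$ is then an isomorphism over $\Spec B_{r_j}$ for every good $r_j$. For $m\in\Sigma(P)$, the $H$-invariants of weight $m$ in $B$ are exactly $R_m$.

Let $B_{\leq d}$ be the span of the products of at most $d$ elements of $E$, and set
\[
W=\Proj\bigoplus_{d\geq0}B_{\leq d}\,z^d .
\]
This is a reduced projective $G$-scheme that contains $\Spec B=\{z\neq0\}$ as a dense open subset. It is irreducible if $\cU$ is. We obtain the morphism $\iota$.

Each $r_j$ has a weight with coordinate sum at least $1$, and $R_0$ is finite-dimensional. So there is an integer $C>0$ such that $R_{\ell\wh c}\subset B_{\leq C\ell}$ for all $c\in P$ and $\ell>0$. Let $\cL_c$ be $\cO_W(C+1)$ twisted by the rational character of $T$ corresponding to $\wh c$. We choose the sign so that, for large divisible $\ell$, the invariant sections of $\cL_c^\ell$ are the $H$-invariants of weight $\ell\wh c$ in $B_{\leq(C+1)\ell}$. By the choice of $C$, these sections form all of $R_{\ell\wh c}$, and each of them vanishes on $\{z=0\}$. This proves (1), and shows that
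\[
W^{ss}(\cL_c)=\bigcup_{\ell>0}\ \bigcup_{s\in R_{\ell\wh c}}\Spec B_s .
\]
The preimage of this set in $\cU$ is $\cU^{ss}(c)$. The invariant section $z$ trivializes $\cO_W(1)$ on $\Spec B$, so $\iota^*\cL_c=L^{\wh c}$.

In the union above it suffices to take for $s$ the monomials in the $r_j$. The weights of the generators that are not good lie on a single ray. If $c$ is good, each monomial of weight $\ell\wh c$ therefore has a good factor. Hence $\wh Z\to W$ is an isomorphism over $W^{ss}(\cL_c)$, which proves (2).
\end{proof}

\subsection{K-moduli stacks as global VGIT quotients}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Part (2) is Proposition \ref{prop:extend}, since $S\to\cF$ factors through an open substack of finite type.

By Theorems \ref{thm:polytopes} and \ref{thm:Kmoduli}, the stack $\cU_P$ is of finite type. The ampleness of $\Lambda_c$ on $\ove M^K(c)$ and Proposition \ref{prop:extend} give $\cM^K(c)\subset\cU_P^{ss}(c)$. Proposition \ref{prop:vanish} gives the opposite inclusion. This proves (1).

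Choose a rational triangulation of $P$ in which each of the finitely many polytopes $\Kss(x)\cap P$ is a subcomplex. Then $\cM^K(c)$ is the same stack $\cM_\tau$ for all rational $c$ in a relatively open simplex $\tau$. Moreover, $\cM_\tau\subset\cM^K(p)$ for every vertex $p$ of $\tau$. Condition (b) of Proposition \ref{prop:fg} now follows from (1). Condition (a) follows from Proposition \ref{prop:vanish}, because $\cU_P$ is reduced. Hence $R(\cU_P,P)$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s\in R_{\ell\wh c}$ with $\ell>0$. Its nonvanishing locus is contained in $\cM^K(c)$, and a power of $s$ descends to a section of an ample line bundle on $\ove M^K(c)$. The nonvanishing locus is therefore the preimage of an affine open subset of $\ove M^K(c)$. So every rational point of $P$ is good. We apply Proposition \ref{prop:master} and use $\cU_P^{ss}(c)=\cM^K(c)$.

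On both sides the wall-crossing morphisms are induced by inclusions of open substacks. They commute with the isomorphisms, which are all restrictions of the one morphism $\iota$. The assertion on the CM line bundle follows from \eqref{eq:CM}.
\end{proof}

\section{VGIT across the Calabi--Yau wall}\label{sec:CY}

In this section $k=1$. We fix $\cC\subset\cF$ and $a$ as in Theorem \ref{thm:CY}. Since $\cD\sim_\bQ-K_{\cX/S}+f^*\eta_1$, we have
\begin{equation}\label{eq:CY}
\Lambda_c=\lambda_1+(c-1)\langle\cD\rangle^{n+1}.
\end{equation}
The $\bQ$-line bundle $\eta_1$ is the Hodge line bundle of the family of Calabi--Yau pairs $(\cX,\cD)$. For $c>1$, the CM line bundle of $(\cX,c\cD)$ is $\langle K_{\cX/S}+c\cD\rangle^{n+1}=(c-1)^n\Lambda_c$.

\subsection{The two sides of the wall}

For rational $c\in[a,1)$, let $\cM_\cC(c)$ be the normalization of $\cC\cap\cM^K(c)$. It is finite over $\cM^K(c)$, so it has a projective good moduli space on which $\Lambda_c$ is ample. By Theorem \ref{thm:polytopes}, there is a rational number $b\in(a,1)$ such that $\cM_\cC(c)$ is constant for $c\in[b,1)$. In particular, $(X,D)$ is lc for every point of $\cM_\cC(b)$.

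Let $\cC^\circ$ be the normalization of the open locus of $\cC$ where $(X,D)$ is klt. By Lemma \ref{lem:theta}, we have $\cC^\circ\subset\cM_\cC(b)$. The general point of $\cC^\circ$ lies in $\cM_\cC(c)$ for all $c\in[a,1)$, by convexity.

\begin{theorem}[{\cite{KX20,Kol23,PX17}}]\label{thm:KSBA}
For $0<\epsilon\ll1$, the normalization $\cS$ of the KSBA compactification of $\cC^\circ$ is a proper Deligne--Mumford stack containing $\cC^\circ$ as a dense open substack. In its universal family, $-K_{\cX/\cS}$ and $\cD$ are $\bQ$-Cartier and relatively ample, $K_{\cX/\cS}+\cD$ is relatively $\bQ$-linearly trivial, and the fibers $(X,(1+\epsilon)D)$ are slc. The CM line bundle, and hence $\Lambda_{1+\epsilon}$, is ample on the coarse space $\ove S$.
\end{theorem}

We also use the b-semiampleness theorem \cite{BFMT25}. It states that the moduli part of an lc-trivial fibration is b-semiample, provided that the boundary is effective on the generic fiber.

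Choose a smooth projective variety $S'$ with a generically finite surjection onto $\cS$. The induced family over $S'$ has slc fibers, so its discriminant vanishes on every birational model of $S'$. Its moduli part is therefore the pullback of $\eta_1$. This pullback is thus semiample, and since $\ove S$ is normal, $\Lambda_1$ is semiample on $\ove S$. The Baily--Borel compactification is
\[
\ove M^{\mathrm{BB}}=\Proj\bigoplus_mH^0(\cS,m\Lambda_1).
\]
It also follows that $\Lambda_c$ is ample on $\ove S$ for $c\in(1,1+\epsilon]$. We set $\cM_\cC(c)=\cS$ for these $c$.

Let $\cU$ be the normalization of $\cC\cap\cU_{[a,b]}$, and let $\cV$ be the stack obtained by gluing $\cU$ and $\cS$ along $\cC^\circ$. It is normal, irreducible, quasi-separated and of finite type. The universal families glue, and so do $\lambda_0$ and $\lambda_1$. The proof of Lemma \ref{lem:quotient} gives a presentation $\cV=[Z/\GL_N]$.

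\subsection{Comparison of limits}

Let $0\in C$ be a germ of a smooth curve, and let $\xi\colon C\setminus\{0\}\to\cC^\circ$ be a morphism. A \emph{filling} of $\xi$ is an extension $x\colon C\to\cV$. For two fillings $x$ and $y$, the bundles $x^*\Lambda_c$ and $y^*\Lambda_c$ are identified away from $0$. Define $h_{x,y}(c)$ by
\[
x^*\Lambda_c=y^*\Lambda_c+h_{x,y}(c)\,[0].
\]
This is an affine function of $c$, and $h_{x,y}+h_{y,z}=h_{x,z}$. If $s$ is a rational section of $m\Lambda_c$ that is regular and not identically zero along $\xi$, then
\begin{equation}\label{eq:ord}
\ord_0(x^*s)=\ord_0(y^*s)+m\,h_{x,y}(c).
\end{equation}

\begin{lemma}\label{lem:Kmin}
Let $c\in[a,1)$ be rational, let $x$ be a filling in $\cM_\cC(c)$, and let $z$ be a filling in $\cU$. Then $h_{z,x}(c)\geq0$, and the inequality is strict if $z(0)\notin\cM_\cC(c)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:extend}, there is a section over $\cU$ of a positive multiple of $\Lambda_c$ that is nonzero at $x(0)$ and vanishes outside $\cM_\cC(c)$. Apply \eqref{eq:ord}.
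\end{proof}

The next lemma is a version of the height inequality of \cite{WX14}.

\begin{lemma}\label{lem:CYmin}
Let $x$ be a filling in $\cM_\cC(b)$, and let $y$ be a filling in $\cS$. Then $h_{x,y}(c)=\gamma(c-1)$ for some $\gamma\geq0$. If $\gamma=0$, then $x(0)$ and $y(0)$ lie in $\cC^\circ$.
\end{lemma}

\begin{proof}
Let $(\cX,\cD)$ and $(\cX',\cD')$ be the families given by $x$ and $y$. By inversion of adjunction, the pairs $(\cX,\cD+\cX_0)$ and $(\cX',(1+\epsilon)\cD'+\cX_0')$ are lc. Let $Y$ be the normalized graph of $\cX\dashrightarrow\cX'$, with projections $p$ and $q$. Let $A$ and $A'$ denote log discrepancies with respect to $(\cX,\cD+\cX_0)$ and $(\cX',\cD'+\cX'_0)$.

Both log canonical divisors are pulled back from $C$. Hence
\[
p^*(K_\cX+\cD)-q^*(K_{\cX'}+\cD')=\alpha Y_0,\qquad\text{where}\quad h_{x,y}(1)=(n+1)V\alpha .
\]
It follows that $A'(F)-A(F)=\alpha\ord_F(Y_0)$ for every component $F$ of $Y_0$. Taking for $F$ a component of $\cX_0$ gives $\alpha\geq0$, and taking a component of $\cX'_0$ gives $\alpha\leq0$. So $h_{x,y}(1)=0$ and $A'(F)=A(F)$.

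Consider the $\bQ$-divisor $B=p^*\cD-q^*\cD'$, which is supported on $Y_0$. If $F$ is a component of $\cX_0$, then $\ord_F\cD=0$ and $A'(F)=0$. Since $(\cX',(1+\epsilon)\cD'+\cX'_0)$ is lc, we also get $\ord_F\cD'=0$. Thus $p_*B=0$. As $-B$ is $p$-nef, the negativity lemma \cite[Lemma 3.39]{KM98} gives $B\geq0$. By \eqref{eq:CY}, the slope of $h_{x,y}$ is
\[
\gamma=\sum_{j=0}^nB\cdot(p^*\cD)^j\cdot(q^*\cD')^{n-j}\ \geq\ q_*B\cdot(\cD')^n\ \geq\ 0 .
\]

Suppose that $\gamma=0$. Then $q_*B=0$, because $\cD'$ is relatively ample. As $B$ is $q$-nef, the negativity lemma now gives $B=0$. So $\cX$ and $\cX'$ are the ample model of the same divisor on $Y$, and the two families are isomorphic. Their central fiber has $X_0$ klt and $(X_0,(1+\epsilon)D_0)$ lc, so $(X_0,D_0)$ is klt. Hence $x$ is a filling in $\cC^\circ$, and $y\simeq x$ because $\cS$ is separated.
\end{proof}

\begin{prop}\label{prop:CYextend}
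Let $c\in[a,1+\epsilon]$ be rational and let $m>0$.
\begin{enumerate}
\item If $c\neq1$, then every section of $m\Lambda_c$ over $\cM_\cC(c)$ extends to $\cV$, and the extension vanishes outside $\cM_\cC(c)$.
\item Every section of $m\Lambda_1$ over $\cS$ extends to $\cV$. For $m$ sufficiently divisible, these extensions have no common zero on $\cS\cup\cM_\cC(b)$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard a nonzero section $s$ as a rational section on the normal stack $\cV$. Every point of $\cV$ is of the form $z(0)$, where $z$ is a filling of a morphism $\xi$ whose image lies in $\cC^\circ\cap\cM_\cC(a)$ and avoids the zeros of $s$. It suffices to compute $\ord_0(z^*s)$ for such $z$. Our good moduli spaces are proper. After a finite base change, $\xi$ therefore has a filling $x$ in $\cM_\cC(b)$, a filling $y$ in $\cS$ and, if $c<1$, a filling $x_c$ in $\cM_\cC(c)$.

Suppose that $c<1$ and $z(0)\notin\cM_\cC(c)$. By \eqref{eq:ord}, we must show that $h_{z,x_c}(c)>0$. If $z(0)\in\cU$, this is Lemma \ref{lem:Kmin}. Otherwise $z(0)\in\cS\setminus\cC^\circ$. Then Lemma \ref{lem:CYmin} gives $h_{z,x}(c)>0$, and Lemma \ref{lem:Kmin} gives $h_{x,x_c}(c)\geq0$.

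Suppose now that $c\geq1$ and $z(0)\notin\cS$. If $z(0)\in\cM_\cC(b)$, then Lemma \ref{lem:CYmin} shows that $h_{z,y}(1)=0$, and that $h_{z,y}(c)>0$ for $c>1$. Otherwise $z$ is a filling in $\cM_\cC(c')$ for some $c'\in[a,b)$. Lemma \ref{lem:Kmin} gives $h_{z,x}(c')\leq0<h_{z,x}(b)$. As $h_{z,x}$ is affine, we get $h_{z,x}(c)>0$. Lemma \ref{lem:CYmin} gives $h_{x,y}(c)\geq0$, so $h_{z,y}(c)>0$.

By \eqref{eq:ord}, this proves (1) and the first assertion of (2). For the second, let $z(0)\in\cM_\cC(b)$. By semiampleness there is a section of $m\Lambda_1$ that is nonzero at $y(0)$. Since $h_{z,y}(1)=0$, it is also nonzero at $z(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
Let $P=[a,1+\epsilon]$. By Proposition \ref{prop:CYextend} and ampleness, every rational $c\neq1$ in $P$ is good and satisfies $\cV^{ss}(c)=\cM_\cC(c)$. Moreover, $\cV^{ss}(1)$ contains $\cS\cup\cM_\cC(b)$.

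Subdivide $P$ at the K-moduli walls and at $1$. For $\tau\subset[a,1)$, let $\cM_\tau=\cM_\cC(c)$ with $c\in\tau$. For $\tau\subset[1,1+\epsilon]$, let $\cM_\tau=\cS$. These substacks are dense in $\cV$, so condition (a) of Proposition \ref{prop:fg} holds. Condition (b) follows from the previous paragraph. Hence $R(\cV,P)$ is finitely generated, and Proposition \ref{prop:master} applies. It gives (1) and (3). It also gives (2), because $H^0(\cV,m\Lambda_1)=H^0(\cS,m\Lambda_1)$.
\end{proof}

\begin{remark}
We do not claim that the points of $[W^{ss}(\cL_1)/G]$ represent pairs. For a modular stack at the Calabi--Yau wall, see \cite{ABB23}.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Log del Pezzo pairs and plane curves}

\begin{corollary}
For each degree $1\leq d\leq9$, the K-moduli stacks of log del Pezzo pairs $(X,cD)$ of degree $d$, with $D\in|-K_X|$ and $0<c<1$, all occur in one variation of GIT on a smooth projective scheme.
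\end{corollary}

This includes degree $1$, and the range $c\leq\frac14$ in degree $2$.

\begin{proof}
Apply Theorem \ref{thm:main} with $n=2$, $k=I_1=1$, $V=d$, and an interval $P$ containing all the walls in its interior. It remains to make $W$ smooth. The $\bQ$-Gorenstein deformations of klt del Pezzo surfaces are unobstructed (cf.\ \cite[Proposition 3.1]{HP10}), so $\cF$ is smooth. In the notation of Proposition \ref{prop:master}, $\wh Z$ is thus a smooth dense open subset of $W$. Its complement is the common zero locus of the sections $r_j$.

Take an equivariant resolution $\pi\colon W'\to W$ by blowups with centers outside $\wh Z$. Let $F$ be an effective invariant divisor supported outside $\wh Z$ such that $-F$ is $\pi$-ample. The underlying line bundle of $\cL_c$ does not depend on $c$, so for small $\rho>0$ all the $\cL'_c=\pi^*\cL_c-\rho F$ are ample. After decreasing $\rho$, each $r_j$ vanishes along each component of $F$ to an order greater than this twist requires. So, for $\ell$ divisible, every element of $R_{\ell\wh c}$ gives an invariant section of $(\cL'_c)^\ell$ that vanishes outside $\wh Z$. There are no other invariant sections, as one sees by restricting to $\wh Z$. Hence the semistable loci are unchanged.
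\end{proof}

\begin{corollary}
Let $d\geq4$. The following compactifications of the moduli space of plane curves of degree $d$ are quotients in one variation of GIT: the classical GIT quotient, all the K-moduli spaces of \cite{ADL24}, the Baily--Borel compactification, and the normalization of Hacking's space \cite{Hac04}.
\end{corollary}

\begin{proof}
Let $\cC$ be the closure of the locus of couples $(\bP^2,\frac3dC)$ with $\deg C=d$, and apply Theorem \ref{thm:CY} with $a$ in the first chamber. By \cite{ADL24}, the K-moduli spaces are normal, and the first of them is the classical GIT quotient.
\end{proof}

\subsection{CM volumes}

Let $\cC\subset\cF$ be an irreducible closed substack, and let $Q$ be the relative interior of $\Kss(x)\cap\Delta$ for general $x\in\cC$. For rational $c\in Q$, let $\ove M_\cC(c)\subset\ove M^K(c)$ be the image of $\cC\cap\cM^K(c)$.

\begin{corollary}
The varieties $\ove M_\cC(c)$, $c\in Q$, are birational to one another. If their dimension $r$ is positive, then the function $c\mapsto\big(\Lambda_c^r\cdot\ove M_\cC(c)\big)^{1/r}$ is concave. In particular, the volume of the CM line bundle on $\ove M_\cC(c)$ is log-concave in $c$.
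\end{corollary}

\begin{proof}
Choose a compact rational polytope $P\subset Q$ of the same dimension as $Q$, containing the points under consideration in its relative interior. Let $R'$ be the image of $R(\cU_P,P)$ under restriction to $\cC$. It is a domain, and $\ove M_\cC(c)=\Proj\bigoplus_\ell R'_{\ell\wh c}$. Let $c$ be in the relative interior of $P$. Every nonzero homogeneous element of $R'$ then divides a nonzero element of some $R'_{\ell\wh c}$. So the function field of $\ove M_\cC(c)$ is the field of fractions of weight zero of $R'$, which does not depend on $c$.

Let $c''=tc+(1-t)c'$ with $t\in(0,1)$ rational. Pull the three ample classes back to nef classes $N_c,N_{c'},N_{c''}$ on a common resolution. Their multiples are the moving parts of the linear series given by the graded pieces of $R'$. The inclusions $R'_mR'_{m'}\subset R'_{m+m'}$ therefore show that $N_{c''}-tN_c-(1-t)N_{c'}$ is $\bQ$-effective. By monotonicity of the volume and the Khovanskii--Teissier inequalities,
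\[
(N_{c''}^r)^{1/r}\geq\big((tN_c+(1-t)N_{c'})^r\big)^{1/r}\geq t(N_c^r)^{1/r}+(1-t)(N_{c'}^r)^{1/r}.
\]
By \eqref{eq:CM}, the CM volume differs from $N_c^r$ by the log-concave factor $(1-|c|)^{nr}$.
\end{proof}

\end{document}
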